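\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\topic}[1]{\medskip\noindent{\scshape #1}\par\nobreak\smallskip}

\title{THE SQUARE ROOT THRESHOLD\\ FOR HEEGAARD GENUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The Heegaard genus of the finite covers of a closed 3-manifold grows at most linearly in their degree. Lackenby \cite{L1,L2} discovered that much slower growth forces the covers to have a special structure. In this paper we determine, for regular covers, how slow the growth must be to force a fibration over the circle, and how small a strongly irreducible Heegaard surface can be.

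For a closed orientable 3-manifold $M$, write $\chi_-^h(M)$ for the least value of $-\chi(F)$ among its Heegaard surfaces $F$. Such a surface is \emph{strongly irreducible} if every compression disc on one side meets every compression disc on the other. Write $\chi_-^{sh}(M)$ for the least value of $-\chi(F)$ among these surfaces, with value $\infty$ when there are none. The \emph{infimal strong Heegaard gradient} of $M$ is $\liminf \chi_-^{sh}(M_i)/d_i$, where $M_i$ runs over the finite covers of $M$ and $d_i$ is the degree.

Our starting point is Theorem 1 of \cite{L1}. It makes three assertions about regular covers $M_i$ of a closed orientable negatively curved 3-manifold:
\begin{enumerate}
\item[(a)] if $\chi_-^h(M_i)=o(d_i^{1/2})$, then eventually $b_1(M_i)>0$;
\item[(b)] $\chi_-^{sh}(M_i)$ is at least a positive constant times $d_i^{1/2}$;
\item[(c)] if $\chi_-^h(M_i)=o(d_i^{1/4})$, then eventually $M_i$ fibres over the circle.
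\end{enumerate}
These were offered as evidence for two conjectures from \cite{L2}. One of them, the Heegaard gradient conjecture, follows in the closed case from Agol's virtual fibring theorem \cite{Agol}. The other predicts that the bound in (b) can be made linear, for all finite covers.

\medskip
\noindent{\bf Strong Heegaard gradient conjecture.} \emph{The infimal strong Heegaard gradient of a closed orientable hyperbolic 3-manifold is always positive.}
\medskip

It follows from work of Breuillard and Tointon \cite{BT} that the exponent in (a) can be replaced by any number less than $1$ (see Lemma~\ref{cyclic}). Maher \cite{Maher} and Renard \cite{Renard} obtained versions of (b) and (c) for covers that need not be regular, with bounds on the genus below $\log\log d_i$. For the cyclic covers dual to a fixed non-fibred class, the genus grows linearly \cite{L2}, as does the rank of the fundamental group \cite{DFV,DeBlois}. Agol's theorem does not say which covers fibre, and as far as we know the exponents in (b) and (c) have not been improved. Our main theorem shows that the optimal exponent is $1/2$ in both cases.

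\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item[(1)] Let $M$ be a closed orientable 3-manifold with a negatively curved Riemannian metric. There is a constant $c>0$ such that every regular cover $M'$ of finite degree $d$ with $\chi_-^h(M')<c\sqrt d$ fibres over the circle.
\item[(2)] Some closed orientable hyperbolic 3-manifold has regular covers $M_i$, with degrees $d_i\to\infty$, that do not fibre over the circle and satisfy $\chi_-^h(M_i)\le 7\sqrt{d_i}$.
\item[(3)] Some closed orientable hyperbolic 3-manifold has, for every $n\ge1$, a regular cover $M_n$ of degree $n^2$ with $\chi_-^{sh}(M_n)\le 24n-4$. In particular, the strong Heegaard gradient conjecture is false.
\end{enumerate}
\end{theorem}

So (1) strengthens (c), and by (2) it is best possible up to the constant. By (3), the same is true of Lackenby's bound (b).

Following \cite{L1}, a family of covers has \emph{bounded irregularity} if there is an upper bound for the index in $\pi_1M$ of the normaliser of $\pi_1M_i$. The improvement extends to such families.

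\begin{corollary}
Let $M$ be as in Theorem~\ref{main}(1), and let $M_i$ be covers with finite degrees $d_i$ and bounded irregularity. If $\chi_-^h(M_i)/\sqrt{d_i}\to0$, then all but finitely many $M_i$ fibre over the circle.
\end{corollary}

\begin{proof}
Only finitely many subgroups occur as normalisers. So each $M_i$ is a regular cover of one of finitely many manifolds, with degree at least a fixed positive multiple of $d_i$. Apply Theorem~\ref{main}(1) to each of these manifolds.
\end{proof}

The proof of (1) rests on two competing estimates. A cover with small genus has large diameter. If it does not fibre, this makes the rank of its fundamental group large, and hence its genus too. The covers in (2) are metabelian, and the two estimates balance for them. The covers in (3) are abelian covers of a surface bundle. Their Heegaard surfaces consist roughly of two fibres together with a knotted tube that runs once around the base circle.

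We do not know whether every closed hyperbolic 3-manifold has zero infimal strong Heegaard gradient, or whether (a) holds under the hypothesis $\chi_-^h(M_i)=o(d_i)$. Nor do we determine the thresholds for arbitrary irregular covers.

\section{Background material}

Covers are assumed to be connected. By geometrisation, a closed negatively curved 3-manifold is hyperbolic, and so we work with hyperbolic manifolds from now on.

\topic{Heegaard genus and diameter}

Let $M$ be a closed orientable hyperbolic 3-manifold, and fix a finite generating set for $\pi_1M$. Each finite quotient $G$ of $\pi_1M$ then has a Cayley graph, with diameter $\delta(G)$, say. Its Cheeger constant $h(G)$ is the minimum of $|\partial A|/|A|$ over subsets $A\subset G$ with $0<|A|\le|G|/2$. Here $\partial A$ is the set of edges joining $A$ to its complement. Theorem 9 and Proposition 10 of \cite{L1} give the following.

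\begin{theorem}\label{cheeger}
There is a constant $k_1>0$ such that every regular cover $M'$ of $M$, with finite degree $d\ge2$ and covering group $G$, satisfies $h(G)\le k_1\chi_-^h(M')/d$.
\end{theorem}

\begin{corollary}\label{diam}
In this situation, $\delta(G)\,\chi_-^h(M')\ge d/(2k_1)$.
\end{corollary}

\begin{proof}
Let $0<|A|\le d/2$. The average of $|Ag\setminus A|$ over $g\in G$ is $|A|(d-|A|)/d\ge|A|/2$. This function of $g$ is subadditive, and is at most $|\partial A|$ on generators and their inverses. So it never exceeds $\delta(G)|\partial A|$. Hence $h(G)\ge1/(2\delta(G))$.
\end{proof}

Groups with large diameter are described by a theorem of Breuillard and Tointon. We need the case $\beta=3/4$ of Theorem 1.3 of \cite{BT}.

\begin{theorem}\label{bt}
For each $\epsilon>0$ there is a constant $k_2$ with the following property. If a finite group $G$ has a Cayley graph with diameter $\delta\ge|G|^\epsilon$, then it has a normal subgroup $H$, all of whose elements have word length at most $k_2\delta^{3/4}$, such that $G/H$ has an abelian subgroup of index at most $k_2$.
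\end{theorem}

\topic{Acylindrical actions}

An action on a tree is \emph{$k$-acylindrical} if no non-trivial element fixes a path with more than $k$ edges. It is \emph{minimal} if there is no proper invariant subtree. The rank of a group is the least size of a generating set. The next theorem is due to Weidmann \cite{Weidmann}.

\begin{theorem}\label{weid}
Let $\Gamma$ be a finitely generated, non-cyclic, freely indecomposable group with a minimal $k$-acylindrical action on a tree $T$. Then $T/\Gamma$ has at most $1+2k(\rank(\Gamma)-1)$ vertices.
\end{theorem}

DeBlois, Friedl and Vidussi \cite{DFV} applied this to cyclic covers of 3-manifolds. DeBlois \cite{DeBlois} then made their argument effective by proving the following. (His bound is $14g-12$, which we round up.)

\begin{theorem}\label{deblois}
Let $S$ be a connected two-sided incompressible surface of genus $g$ in a closed orientable hyperbolic 3-manifold $M$. Suppose that $S$ is not a fibre and does not separate $M$ into two twisted $I$-bundles. Then the action of $\pi_1M$ on the tree dual to $S$ is $14g$-acylindrical.
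\end{theorem}

\topic{Hyperbolic surface bundles}

Let $f$ be an orientation-preserving homeomorphism of a closed orientable surface $S$ of genus at least two, and let $\gamma$ be an essential simple closed curve in $S$. By Thurston's theorem, the mapping torus of $f$ is hyperbolic when $f$ is pseudo-Anosov. We will use the following two results, due respectively to Long and Morton \cite{LM} and to Fathi \cite{Fathi}.

\begin{theorem}\label{lm}
If $f$ is pseudo-Anosov, then removing a copy of $\gamma$ in a fibre from the mapping torus leaves a finite volume hyperbolic 3-manifold.
\end{theorem}

\begin{theorem}\label{fathi}
Suppose that no essential curve in $S$ can be isotoped off each of the curves $f^j(\gamma)$, $j\in\Z$. Let $T_\gamma$ be the Dehn twist about $\gamma$. Then $fT_\gamma^k$ is pseudo-Anosov for all but finitely many $k$.
\end{theorem}

\topic{Subsurface projections}

We recall some notions of Masur and Minsky \cite{MM1,MM2}. Let $X$ be a compact connected incompressible subsurface of a compact orientable surface $Y$. We write $Y-X$ for the closure of its complement. The arc and curve graph of $X$ has a vertex for each isotopy class of essential arc or essential non-peripheral curve, with edges recording disjointness. An essential arc or curve $\alpha$ in $Y$ \emph{cuts} $X$ if, when in minimal position with respect to the frontier of $X$, some component of $\alpha\cap X$ gives a vertex of this graph. If $\alpha$ and $\beta$ both cut $X$, then $d_X(\alpha,\beta)$ is the diameter of the set of all vertices arising from $\alpha$ or $\beta$.

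The subsurfaces to which we project all have genus two or three and at most two boundary curves. We need the following standard facts.
\begin{itemize}
\item The function $d_X$ satisfies the triangle inequality, and $d_X(\alpha,\beta)\le1$ when $\alpha$ and $\beta$ are disjoint.
\item There is an absolute constant $K\ge1$ such that $d_X(\alpha,\beta)\le K$ when $\alpha$ and $\beta$ meet in at most two points.
\item If $g$ is supported in $X$ and is pseudo-Anosov there, then $d_X(\alpha,g^k\beta)\to\infty$.
\item If $\partial Y\subset\partial X$, then every essential arc in $Y$ cuts $X$.
\end{itemize}

\section{The proof of the main theorem}

The three parts of Theorem~\ref{main} are proved independently, and notation is reset at the start of each.

\topic{The fibring criterion}

Fix a closed orientable hyperbolic 3-manifold $M$ and a finite generating set for $\pi_1M$. The Thurston norm \cite{Thurston} of a cohomology class $\phi$ is denoted by $\|\phi\|$. We first express Theorem~\ref{bt} in terms of this norm.

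\begin{lemma}\label{cyclic}
For each $\epsilon>0$ there is a constant $k_3>0$ with the following property. Let $M'$ be a regular cover of $M$ of sufficiently large finite degree $d$, whose covering group $G$ has diameter $\delta\ge d^\epsilon$. Then there are an intermediate cover $M_0$, a surjection $\phi\colon\pi_1M_0\to\Z$ and a positive integer $N$ such that
$$\phi(\pi_1M')\subset N\Z\qquad\text{and}\qquad N\ge k_3\,\delta\,\|\phi\|.$$
\end{lemma}

\begin{proof}
Let $H$ be given by Theorem~\ref{bt}, and let $A$ be the abelian subgroup of $G/H$. For large $d$, the diameter of $G/H$ is at least $\delta-k_2\delta^{3/4}\ge\delta/2$. Let $M_0$ correspond to the inverse image of $A$ in $\pi_1M$. Its degree over $M$ is at most $k_2$, so there are only finitely many possibilities for it. We may therefore allow constants to depend on $M_0$.

Fix a splitting $H_1(M_0)=\Z^r\oplus T$, with $T$ finite. Let $\Lambda\subset\Z^r$ be the projection of the kernel of $H_1(M_0)\to A$. It has finite index and contains the image of $\pi_1M'$. Let $\rho$ be the greatest Euclidean distance from a point of $\R^r$ to $\Lambda$. Each element of $A$ is the image of some $(v,\tau)\in\Z^r\oplus T$ with $|v|\le\rho$. So the diameter of $G/H$ is at most a constant times $\rho+1$. Hence, for large $d$, we have $r\ge1$, and $\rho$ is at least a positive constant times $\delta$.

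Let $\xi$ be a shortest non-zero vector of the dual lattice $\Lambda^*$. The transference theorem \cite{Ban} states that $|\xi|\le r/(2\rho)$. Since $\xi$ is primitive, $\xi(\Lambda)=\Z$. So $\xi(\Z^r)=N^{-1}\Z$ for some positive integer $N$. Then $\phi=N\xi$ defines a surjection $\pi_1M_0\to\Z$ that sends $\pi_1M'$ into $N\Z$. Finally, $\|\phi\|$ is at most a constant times $|\phi|$, and $|\phi|\le Nr/(2\rho)$.
\end{proof}

The class $\phi$ varies with the cover and its norm may be large. So it is important that the next estimate, which follows the method of \cite{DFV,DeBlois}, loses only one factor of $\|\phi\|$.

\begin{lemma}\label{rank}
Let $M_0$ be a closed orientable hyperbolic 3-manifold, and let $\phi\colon\pi_1M_0\to\Z$ be a surjection that is not induced by a fibration. If $M'$ is a finite cover of $M_0$ with $\phi(\pi_1M')\subset N\Z$, then $\rank(\pi_1M')\ge N/(28\|\phi\|)$.
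\end{lemma}

\begin{proof}
Let $S$ be a norm-minimising surface dual to $\phi$, with no sphere or torus components. Each component $S_j$ is incompressible and non-separating, and has genus $g_j\le|\chi(S_j)|$. No $S_j$ is a fibre. Otherwise, the remaining components would be parallel to it, and $\phi$ would be a fibred class.

Let $T$ and $T_j$ be the trees dual to $S$ and $S_j$. A path in $T$ with more than $\sum_j14g_j$ edges has, for some $j$, more than $14g_j$ edges coming from $S_j$. Collapsing all the other edges sends it to a path in $T_j$ with more than $14g_j$ edges. So, by Theorem~\ref{deblois}, the action of $\pi_1M_0$ on $T$ is $14\|\phi\|$-acylindrical.

The same is then true of the action of $\pi_1M'$. This action is minimal, because $T/\pi_1M'$ is finite and, each $S_j$ being non-separating, $T$ has no vertex of valence one. Also, $M'$ covers the $N$-fold cyclic cover of $M_0$ dual to $\phi$, which is made from $N$ copies of $M_0$ cut along $S$. So $T/\pi_1M'$ has at least $N$ vertices. Theorem~\ref{weid} gives $N\le28\|\phi\|\rank(\pi_1M')$.
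\end{proof}

Together these give a statement that is stronger than Theorem~\ref{main}(1).

\begin{theorem}\label{product}
For each $\epsilon>0$ there is a constant $k_4>0$ with the following property. If a regular cover $M'$ of $M$, of finite degree $d$, does not fibre over the circle and has $\chi_-^h(M')\le d^{1-\epsilon}$, then
$$\rank(\pi_1M')\,\chi_-^h(M')\ge k_4\,d.$$
\end{theorem}

\begin{proof}
The left-hand side is at least $1$, so we may assume that $d$ is large. By Corollary~\ref{diam}, the diameter $\delta$ of the covering group is at least $d^\epsilon/(2k_1)\ge d^{\epsilon/2}$. Apply Lemma~\ref{cyclic} with $\epsilon/2$ in place of $\epsilon$. The resulting class $\phi$ is not fibred, since a fibration of $M_0$ would lift to $M'$. By Lemma~\ref{rank} and Corollary~\ref{diam},
$$\rank(\pi_1M')\ge\frac{k_3\,\delta}{28}\ge\frac{k_3\,d}{56k_1\,\chi_-^h(M')}.\qedhere$$
\end{proof}

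\begin{proof}[Proof of Theorem~\ref{main}(1)]
The rank of $\pi_1M'$ is at most the Heegaard genus, which is at most $\chi_-^h(M')$. Take $\epsilon=1/2$ in Theorem~\ref{product}. If $M'$ does not fibre, then either $\chi_-^h(M')>\sqrt d$ or $\chi_-^h(M')^2\ge k_4d$. So we may set $c=\min\{1,\sqrt{k_4}\}$.
\end{proof}

\topic{Non-fibred covers with small genus}

To show that our covers do not fibre, we will prove that they acquire no new rational homology. The following lemma is an instance of a known comparison between twisted cohomology and cup products; see \cite{PS}.

\begin{lemma}\label{cup}
Let $Y$ be a compact connected manifold, let $q$ be an odd prime, and let $\psi\in H^1(Y;\F_q)$ be non-zero. Suppose that the only classes in $H^1(Y;\F_q)$ having zero cup product with $\psi$ are the multiples of $\psi$. Then the $q$-fold cyclic cover $Y'$ determined by $\psi$ has $b_1(Y')=b_1(Y)$.
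\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $q$th root of unity, and let $g\in\pi_1Y$ act on $\Q(\zeta)$ as multiplication by $\zeta^{\psi(g)}$. Since $H^1(Y';\Q)=H^1(Y;\Q)\oplus H^1(Y;\Q(\zeta))$, we must show that every crossed homomorphism $z\colon\pi_1Y\to\Q(\zeta)$ is a coboundary. Choose $g_0$ with $\psi(g_0)=1$, and subtract a coboundary so that $z(g_0)=0$. Suppose that $z$ is still non-zero.

Put $\varpi=\zeta-1$. After rescaling, $z$ takes values in $\Z[\zeta]$, not all divisible by $\varpi$. Since $q$ is odd, $\Z[\zeta]/(\varpi^2)=\F_q[\varpi]/(\varpi^2)$. In this ring, write $z=z_0+z_1\varpi$, and note that $\zeta^{\psi(g)}=1+\psi(g)\varpi$. The identity $z(gh)=z(g)+\zeta^{\psi(g)}z(h)$ shows that $z_0$ is a non-zero homomorphism to $\F_q$ and that
$$z_1(gh)=z_1(g)+z_1(h)+\psi(g)z_0(h).$$
So $\psi\cup z_0=0$, and $z_0$ is a multiple of $\psi$. This contradicts $z_0(g_0)=0$.
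\end{proof}

Let $S$ be a closed orientable surface of genus two. Let $a_1,b_1,a_2,b_2$ be a symplectic basis for $H_1(S)$, and let $\gamma$ be a simple closed curve representing $a_1$. Every symplectic automorphism of $H_1(S)$ is induced by a pseudo-Anosov map \cite{Pap}. Choose one, $f$, that acts by
$$a_1\mapsto a_1+b_1,\qquad b_1\mapsto b_1,\qquad a_2\mapsto b_2,\qquad b_2\mapsto-a_2.$$
Let $p=m(m+1)$, where $m$ is a large integer. Form $W$ from $S\times[0,1]$ by surgery on $\gamma\times\{1/2\}$ with slope $p\mu\pm\lambda$. Here $\mu$ is the meridian and $\lambda$ is the longitude lying in $S\times\{1/2\}$. Form $M$ from $W$ by identifying $(x,1)$ with $(f(x),0)$. By Theorem~\ref{lm} and Thurston's Dehn surgery theorem, we may fix $m$ so that $M$ is hyperbolic for either choice of sign.

Equivalently, $W$ is obtained from $S\times[0,1]$ by attaching a solid torus $U$ along an annular neighbourhood $A$ of $\gamma\times\{1\}$, where $A$ winds $p$ times around $U$. With coefficients in $\Z[1/p]$, the inclusion of either boundary component into $W$ is a homology isomorphism. The two copies of each of $a_1$, $a_2$ and $b_2$ are homologous in $W$. The two copies of $b_1$ differ by $\pm\mu=\pm a_1/p$. We choose the sign of the surgery so that $b_1\times\{0\}$ is homologous to $b_1\times\{1\}+a_1/p$.

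Let $M_\infty$ be the infinite cyclic cover of $M$ dual to $S$. Then $H_1(M_\infty;\Z[1/p])=H_1(S;\Z[1/p])$, and a generator $t$ of the covering group acts by
$$a_1\mapsto a_1+b_1,\qquad b_1\mapsto b_1+\frac{a_1+b_1}{p},\qquad a_2\mapsto b_2,\qquad b_2\mapsto-a_2.$$
On $\langle a_1,b_1\rangle$ it has determinant $1$ and trace $2+1/p$. So its eigenvalues there are $u=(m+1)/m$ and $u^{-1}$. On $\langle a_2,b_2\rangle$ it satisfies $t^2=-1$.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $q$ be any prime with $q\equiv3\pmod4$ and $q>\max\{2m+1,6\}$. Put $n=q-1$. Then $u$ and $u^{-1}$ are distinct non-zero elements of $\F_q$. So, over $\F_q$, the map $t^n$ is the identity on $\langle a_1,b_1\rangle$. Over both $\F_q$ and $\Q$, it is $-1$ on $\langle a_2,b_2\rangle$.

Choose a non-zero homomorphism $\theta\colon H_1(M_\infty;\F_q)\to\F_q$ with $\theta\circ t=u\theta$. It vanishes on $a_2$ and $b_2$. We have $\theta(a_1)\ne0$, for otherwise $\theta$ would also vanish on $ta_1=a_1+b_1$. Since $\pi_1M=\pi_1M_\infty\rtimes\Z$ and $u^n=1$, we obtain a surjection
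$$\pi_1M\to\F_q\rtimes\Z/n.$$
Let $M'$ be the corresponding regular cover, which has degree $d=q(q-1)$. Let $Y$ be the $n$-fold cyclic cover of $M$ dual to $S$. Then $M'\to Y$ is the $q$-fold cyclic cover determined by a class $\psi\in H^1(Y;\F_q)$ that restricts to $\theta$ on a lift of $S$.

We first bound the genus of $M'$. The inverse image of $S$ has $n$ components, each a surface $S'$ of genus $q+1$. They cut $M'$ into $n$ copies of a connected $q$-fold cover $W'$ of $W$. Since $\theta(a_1)\ne0$, the inverse images of $A$ and $U$ in $W'$ are connected. So $W'$ is obtained from $S'\times[0,1]$ by attaching one solid torus along one annulus. This amounts to attaching a 0-handle, two 1-handles and a 2-handle, and the 0-handle cancels one of the 1-handles.

Now build $M'$ as follows. Start with $S'\times[0,1]$, which needs one 0-handle and $2(q+1)$ 1-handles. Add the $n$ copies of $W'$ in turn, using one 1-handle for each. Close up with another $S'\times[0,1]$, using one more. Handles of higher index do not affect the count, so the Heegaard genus is at most $2(q+1)+n+1=3q+2$. Thus
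$$\chi_-^h(M')\le6q+2\le7\sqrt d.$$

It remains to show that $M'$ does not fibre. Apply the Wang exact sequence to $M_\infty\to Y$. Over $\Q$, the map $t^n-1$ is invertible, and so $b_1(Y)=1$. Over $\F_q$, we find that $H^1(Y;\F_q)$ has a basis $\phi,\psi,\psi'$. Here $\phi$ is dual to the lift of $S$, and the restrictions of $\psi$ and $\psi'$ to $S$ form a basis for the annihilator of $\langle a_2,b_2\rangle$. Therefore $\psi\cup\psi'$ is non-zero on $S$, and $\phi\cup\psi\cup\psi'\ne0$. If $\psi\cup z=0$, then cupping with $\phi$ and with $\psi'$ shows that $z$ is a multiple of $\psi$. By Lemma~\ref{cup}, $b_1(M')=1$.

So if $M'$ fibred, the fibre group would be $\pi_1M'\cap\pi_1M_\infty$. This has finite index in $\pi_1M_\infty$, which would then be finitely generated. Hence $t$ would preserve a lattice in $H_1(M_\infty;\Q)$. But its trace $2+1/p$ is not an integer.
\end{proof}

\topic{Strongly irreducible surfaces with small genus}

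We will specify a surface in a bundle by a sequence of subsurfaces of the fibre, in the spirit of Floyd and Hatcher \cite{FH}. The idea of forcing strong irreducibility by twisting goes back to Casson and Gordon (see \cite{MSS}). Large subsurface distances have been used to control Heegaard surfaces by Johnson, Minsky and Moriah \cite{JMM} and by Johnson \cite{Johnson}. What we need in addition is that one fixed amount of twisting works in all the covers at once.

Set $L=2K+10$, where $K$ is the constant from Section 2. Let $S$ be a closed orientable surface of genus five. Choose subsurfaces $R\subset Q\subset S$ of genus three and four, each with one boundary curve. We now choose four one-holed tori $A,B,C,B'$ and a homeomorphism $f$, in order. At each stage, the required inequalities are achieved by applying a high power of a pseudo-Anosov map of the relevant subsurface.

First choose $A\subset R$, and put $Z=R-A$. Choose $B$ and $C$ in $Z$ so that
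\begin{equation}\label{eZ}
d_Z(\partial B,\partial C)\ge L.
\end{equation}
Put $X=R-C$. Both $\partial A$ and $\partial B$ cut $X$, the latter because it crosses $\partial C$. Choose $B'\subset X$ so that
\begin{equation}\label{eX}
d_X(\partial A,\partial B')\ge L,\qquad d_X(\partial B,\partial B')\ge L.
\end{equation}
Put $X'=Q-B'$. Take a homeomorphism $f$ of $S$, supported in $Q$, with $f(B)=B'$. Then $\partial C$, $\partial R$ and $f(\partial R)$ are non-peripheral curves in $X'$. After composing $f$ with a map supported in $X'$, we may assume that
\begin{equation}\label{eXX}
d_{X'}(\partial C,f(\partial R))\ge L,\qquad d_{X'}(\partial R,f(\partial R))\ge L.
\end{equation}
Finally, let $\gamma$ be the image of $\partial Q$ under a map supported in $S-R$, chosen so that $d_{S-R}(\gamma,\partial Q)\ge3$. Then $\gamma$ is separating and disjoint from $R$. It crosses every essential curve of $S$ that lies in $S-Q$, including $\partial Q$.

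\begin{lemma}
For some integer $k$, the map $\Phi=fT_\gamma^k$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
We verify the hypothesis of Theorem~\ref{fathi}. The curves $\gamma$ and $f(\gamma)$ cut $X'$, since they cross $\partial Q$. They are disjoint from $\partial R$ and $f(\partial R)$ respectively. So $d_{X'}(\gamma,f(\gamma))\ge L-2\ge3$, by (\ref{eXX}). An essential curve $\alpha$ that can be isotoped off both therefore does not cut $X'$. It cannot be isotoped into $S-Q$, so it is isotopic into $B'$.

Suppose that $\alpha$ can also be isotoped off $f^{-1}(\gamma)$. The same reasoning applies to $f(\alpha)$, so $\alpha$ is isotopic into $B$ as well. Then $\alpha$ cuts $X$ and can be isotoped off both $\partial B$ and $\partial B'$. This contradicts (\ref{eX}).
\end{proof}

Let $M$ be the mapping torus of $\Phi$, which is hyperbolic. Choose a surjection $H_1(S)\to\Z$ that vanishes on $H_1(Q)$, and let $S_n$ be the associated $n$-fold cyclic cover of $S$. The maps $f$ and $T_\gamma$ have lifts supported in the inverse images of $Q$ and of a neighbourhood of $\gamma$. These lifts commute with the covering group. They give a lift of $\Phi$, which we also call $\Phi$. The mapping torus of $\Phi^n\colon S_n\to S_n$ is then a regular cover $M_n$ of $M$, with covering group $(\Z/n)^2$. We view it as
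$$M_n=(S_n\times\R)\,/\,(x,s)\sim(\Phi^n(x),s+2n+2).$$
Identify $Q$ with one of its lifts to $S_n$. Then $\Phi$ agrees with $f$ on $R$, and in particular $\Phi(B)=B'$.

Define subsurfaces $V_j$ of $S_n$ by
$$V_0=R,\qquad V_1=A,\qquad V_2=S_n-C,$$
$$V_{2i+1}=\Phi^i(B),\qquad V_{2i+2}=\Phi^i(R)\qquad(1\le i\le n).$$
Extend this to all $j\in\Z$ by $V_{j+2n+2}=\Phi^n(V_j)$, so that $V_{-1}=B$. Put $W_j=S_n-V_j$. Each of these subsurfaces is connected and has one boundary curve. For even $j$, the interior of $V_j$ contains $V_{j-1}$ and $V_{j+1}$. For odd $j$, the interior of $W_j$ contains $W_{j-1}$ and $W_{j+1}$. Write $Y_j$ for $V_j$ when $j$ is even, and for $W_j$ when $j$ is odd.

The sequence has the following property.
\begin{itemize}
\item[$(*)$] For $2\le j\le2n+1$, there is a subsurface $X_j\subset Y_j$ with $\partial Y_j\subset\partial X_j$ and $d_{X_j}(\partial V_{j-1},\partial V_{j+1})\ge L$.
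\end{itemize}
Indeed, take $X_{2i+2}=\Phi^i(X)$ and $X_{2i+3}=\Phi^i(X')$ for $0\le i\le n-1$. The cases $j=2$ and $j=3$ are the first inequalities in (\ref{eX}) and (\ref{eXX}). The other cases are the images under $\Phi^i$ of the second inequalities.

The two remaining indices behave in the opposite way. The subsurfaces $V_{-1}=B$ and $V_1=A$ are disjoint in $V_0$. Similarly, $W_0=S_n-R$ and $W_2=C$ are disjoint in $W_1$.

Let $V$ and $W$ be the images in $M_n$ of $\bigcup_jV_j\times[j,j+1]$ and $\bigcup_jW_j\times[j,j+1]$. Let $\Sigma$ be their common boundary. It consists of vertical annuli, with cores $\sigma_j=\partial V_j\times\{j+\frac12\}$, joined by horizontal pieces. The piece between $\sigma_0$ and $\sigma_1$ is a copy of $Z$, and we identify it with $Z$.

There are $2n+2$ horizontal pieces. Since $\chi(S_n)=-8n$, the two that adjoin $\sigma_2$ each have Euler characteristic $2-8n$. The others are homeomorphic to $Z$, which has Euler characteristic $-4$. Hence
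\begin{equation}\label{euler}
-\chi(\Sigma)=2(8n-2)+8n=24n-4.
\end{equation}

\begin{lemma}\label{hb}
Both $V$ and $W$ are handlebodies.
\end{lemma}

\begin{proof}
Let $P$ be a possibly disconnected subsurface in the interior of a surface $Y$, such that each component of $Y-P$ meets $\partial Y$. Then $Y$ is obtained from $P$ by attaching bands. So $Y\times[0,1]$ is obtained from $P\times[0,1]$ by attaching 1-handles.

Start with the handlebody $V_1\times[1,2]$, and add the layers $V_j\times[j,j+1]$ for $j=2,\dots,2n+1$ in turn. When $j$ is odd, this just attaches a collar to a subsurface of the boundary. When $j$ is even, it attaches such a collar and then some 1-handles, by the above with $P=V_{j-1}$. The last layer is a copy of $R\times[0,1]$, attached along $B\times\{0\}$ and $A\times\{1\}$. Taking $P=A\sqcup B$, we see that it adds two collars and some 1-handles. So $V$ is a handlebody.

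The argument for $W$ is the same. It starts with $W_2$ and ends with the layer corresponding to $W_1$, in which we take $P=W_0\sqcup W_2$.
\end{proof}

To analyse compression discs, we need to compare the top and bottom of a disc in a product. Statements of this kind appear in the work of Masur and Schleimer \cite{MS}. We prove the version that we use.

\begin{lemma}\label{disc}
Let $Y$ be a compact connected orientable surface with non-empty boundary and negative Euler characteristic. Let $E$ be an essential disc in $Y\times[0,1]$ that meets $\partial Y\times[0,1]$ in vertical arcs. Suppose that at most one arc of $\partial E\cap(Y\times\{0,1\})$ is inessential. Then there is a sequence $\beta_0,\alpha_0,\alpha_1,\beta_1$ of essential arcs in $Y$, with consecutive terms disjoint up to isotopy, such that $\beta_i\times\{i\}$ is a component of $\partial E\cap(Y\times\{i\})$ for $i=0,1$.
\end{lemma}

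\begin{proof}
The surfaces $Y\times\{i\}$ are incompressible, so $\partial E$ cannot be isotoped into either of them. It therefore meets each in the same number $k\ge1$ of arcs.

Suppose first that all these arcs are essential. By the standard elimination of centres (see Theorem 4 of \cite{Thurston}), we may isotope $E$, fixing its boundary, so that the only critical points of the height function are saddles, at distinct heights. No level set then contains a closed curve, so each regular level consists of $k$ arcs. As $\chi(E)=1$, there are $k-1$ saddles. Each alters at most two arcs, and the arcs just above it can be isotoped off those just below.

Let $r=\lfloor(k-1)/2\rfloor$. Since $2r<k$, some arc $\alpha_0$ at the bottom is unaltered by the lowest $r$ saddles. Similarly, some arc $\alpha_1$ at the top is unaltered by the highest $r$ saddles. At most one saddle lies between these two groups. So $\alpha_0$ and $\alpha_1$ are disjoint up to isotopy, and we take $\beta_i=\alpha_i$.

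In general, an inessential arc cuts off a disc from $Y\times\{i\}$. This disc contains no other arc, since the others are essential. Push the inessential arc across this disc and over to the opposite face. There it joins two of the original arcs into one, along a subarc of $\partial Y$. These two arcs are distinct, as $\partial E$ cannot be isotoped into a face. They are essential, and the new arc can be isotoped off them. The new arc is now the only one that can be inessential, and if it is, we repeat the process.

This ends with a disc all of whose arcs are essential. Each of them is, up to isotopy, disjoint from an essential arc of the original disc in the same face. Apply the first case to the new disc to find $\alpha_0$ and $\alpha_1$, and let $\beta_0$ and $\beta_1$ be corresponding original arcs.
\end{proof}

\begin{lemma}\label{arcs}
Let $D$ be a compression disc for $\Sigma$ whose boundary is in minimal position with respect to the curves $\sigma_j$. Then some component $\zeta$ of $\partial D\cap Z$ is an essential arc in $Z$ such that
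$$d_Z(\zeta,\partial B)\le K+4\ \text{ if }D\subset V,\qquad d_Z(\zeta,\partial C)\le K+4\ \text{ if }D\subset W.$$
\end{lemma}

\begin{proof}
Suppose that $D\subset V$. For odd $j$, the surface $F_j=V_j\times\{j+\frac12\}$ is properly embedded in $V$, with boundary $\sigma_j$. It is incompressible, being an essential subsurface of a fibre. So we may isotope $D$, fixing its boundary, to meet these surfaces only in arcs. They cut $V$ into pieces, one for each even $j$ with $0\le j\le2n$. After absorbing collars, the piece is $Y_j\times[0,1]$. In it, $F_{j-1}$ and $F_{j+1}$ appear as $V_{j-1}\times\{0\}$ and $V_{j+1}\times\{1\}$, and the rest of the boundary lies in $\Sigma$.

Let $E$ be a subdisc of $D$ cut off by an outermost arc $e$ of intersection with these surfaces. If there are no arcs, let $E=D$ and let $e$ be empty. Then $E$ lies in one piece $Y_j\times[0,1]$, and $\partial E$ meets $\sigma_{j-1}\cup\sigma_{j+1}$ in at most two points. Since $\sigma_j$ is the core of $\partial Y_j\times[0,1]$, we may assume that $\partial D$ crosses this annulus in vertical arcs.

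We claim that $E$ is essential in this piece. If not, $\partial E$ bounds a disc in the boundary of the piece. This disc cannot contain either of the essential curves $\sigma_{j\pm1}$. So it either lies in $\Sigma$ and is bounded by $\partial D$, or contains a bigon in $\Sigma$ between $\partial D$ and $\sigma_{j\pm1}$. Both are impossible, proving the claim.

Similarly, every arc of $\partial E\cap(Y_j\times\{0,1\})$ other than the one containing $e$ is essential in $Y_j$. For such an arc misses $F_{j\pm1}$, so a disc that it cut off would be a bigon in $\Sigma$ between $\partial D$ and $\sigma_j$. Thus Lemma~\ref{disc} gives arcs $\beta_0,\alpha_0,\alpha_1,\beta_1$. The arc $\beta_0$ meets $\partial V_{j-1}$ at most twice, and $\beta_1$ meets $\partial V_{j+1}$ at most twice.

If $j\ne0$, then all four arcs cut the subsurface $X_j$ in $(*)$. This gives
$$d_{X_j}(\partial V_{j-1},\partial V_{j+1})\le K+3+K<L,$$
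which is a contradiction. So $j=0$ and $Y_j=R$. Since $\partial R\subset\partial Z$, all four arcs cut $Z$, and $d_Z(\partial B,\beta_1)\le K+3$.

Let $\zeta$ be a component of $\beta_1\cap Z$. It is a component of $\partial D\cap Z$, and is essential by minimal position. There are three possibilities. If $\beta_1$ does not contain $e$, then $\zeta=\beta_1$. If it contains $e$ and $e$ is essential in $A$, then $\beta_1$ is in minimal position with respect to $\partial A$. Otherwise, pushing $e$ out of $A$ isotopes $\beta_1$ to an arc in $Z$ that can be made disjoint from $\zeta$. In each case $d_Z(\zeta,\beta_1)\le1$, and so $d_Z(\zeta,\partial B)\le K+4$.

When $D\subset W$, we cut along $W_j\times\{j+\frac12\}$ for even $j$. The pieces are now $Y_j\times[0,1]$ for odd $j$, and $(*)$ forces $E$ to lie in the piece with $j=1$. Here $Y_1=S_n-A$, so $\partial Y_1\subset\partial Z$. The bottom face is $Z\cup W_0$, and the top face contains $W_2=C$. The same argument applies with top and bottom exchanged, and with $C$ and $W_0$ in place of $B$ and $A$.
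\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
By Lemma~\ref{hb}, $\Sigma$ is a Heegaard surface for $M_n$. Suppose that it has disjoint compression discs in $V$ and $W$. We may put their boundaries in minimal position with respect to the curves $\sigma_j$ while keeping them disjoint. Lemma~\ref{arcs} then provides two disjoint essential arcs in $Z$, one within distance $K+4$ of $\partial B$ and the other within distance $K+4$ of $\partial C$. So
$$d_Z(\partial B,\partial C)\le2K+9<L,$$
contradicting (\ref{eZ}). Hence $\Sigma$ is strongly irreducible, and $\chi_-^{sh}(M_n)\le24n-4$ by (\ref{euler}). Since $M_n$ has degree $n^2$, the infimal strong Heegaard gradient of $M$ is zero.
\end{proof}

\end{document}
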